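\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Betti numbers of iterated fibrations]
{The Betti numbers of iterated fibrations with $K(\pi,n)$-fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{55S45, 55R20, 55P62, 03D35}
\keywords{Fibration, $K(\pi,n)$-space, Postnikov system, perturbed
differential, algebraic model, Poincar\'e series, undecidability}

\begin{abstract}
We determine the sequences which occur, along an arithmetic progression, as
the Betti numbers of a simply connected finite Postnikov system. They are
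exactly the nullities of integer matrices computable in logarithmic space,
and three homotopy groups suffice to realize each of them. In particular the
Poincar\'e series need not be rational, so the dual of Serre's question on
loop spaces has a negative answer. Neither the rationality of the series nor
the equality of two such series is decidable. With two homotopy groups the
series is always rational.
\end{abstract}
\maketitle

\section{Introduction}

The cohomology of a fibration with the fiber $K(\pi,n)$ is described,
together with its cup product, by the twisted tensor product of Berikashvili
[1]; see also [2]. Such models are meant to be iterated along a Postnikov
system, and in any one dimension the outcome can be computed [3], [4]. This
leaves open what the cohomology of a finite Postnikov system looks like as a
whole. Over $\Q$ it is the cohomology of a free commutative algebra on
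finitely many generators, and the first question is whether its Poincar\'e
series is rational. This is dual, in the sense of Eckmann and Hilton, to
Serre's question on the loop space of a finite complex.

We show that the answer is negative, and we find exactly which sequences
occur as Betti numbers along an arithmetic progression (Theorem 5.1 below).
For example, there is a simply connected space with three nonzero homotopy
groups, all finitely generated and free, whose Betti number in dimension
$Nn+r$ is $1$ for prime $n$ and $0$ for the other $n\ge1$. Three groups are
needed: with two the Poincar\'e series is rational, although the cup product
is already as complicated as possible (Theorem 6.1). In Section 7 we prove
that no algorithm decides whether the series is rational, or whether two
Postnikov systems have the same Betti numbers. All results concern rational
coefficients.

The closest earlier work is that of Anick, who answered Serre's question [5]
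and encoded Diophantine equations in the Poincar\'e series of loop spaces
[6]. His method uses finitely presented noncommutative algebras, and we know
of no earlier answer to the dual question. Irrational Hilbert series of
commutative rings which are not finitely generated are known in algebraic
geometry [7]. The undecidability results of [8], [9] concern the extension of
maps and not Betti numbers. Three ideas used below come from elsewhere. Linear
partial differential equations with polynomial coefficients can encode
undecidable problems [10]; exponents of monomials can serve as the counters of
a machine [11]; and computations in logarithmic space can be expressed by
inverses and ranks of matrices (see [12]). The main new step is to place the
resulting equations in the differential of a free commutative algebra, in
such a way that all the remaining cohomology can be controlled.

\section{Preliminaries}

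Vector spaces and cohomology are taken over $\Q$, and $\N=\{0,1,2,\dots\}$.
By a \emph{finite Postnikov system} we mean a simply connected $CW$-complex
$X$ whose homotopy groups are finitely generated and almost all zero. We put
$$ b_i(X)=\dim H^i(X),\qquad P_X(t)=\sum_i b_i(X)\,t^i . $$

We use the following facts on Sullivan models [13], [14]. A finite Postnikov
system has a model which is a free graded commutative algebra on finitely
many generators. Let $B$ be simply connected and of finite type, with a
commutative model $A$. Let $Y\to B$ be a fibration with the fiber $K(\pi,n)$,
where $n\ge2$ and $\pi$ is finitely generated of rank $k$. If the cocycles
$\omega_1,\dots,\omega_k\in A^{n+1}$ represent its rational obstruction
class, then
$$ A\otimes\Lambda(u_1,\dots,u_k),\qquad |u_i|=n,\qquad du_i=\omega_i, $$
is a model of $Y$. Every algebra of this form is the model of a fibration with
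$\pi=\Z^k$, since a rational class has an integral multiple and the $u_i$ can
be rescaled.

Put $S=\Q[u_1,\dots,u_k]$ and $\partial_i=\partial/\partial u_i$, and let
$S_n$ be the space of homogeneous polynomials of degree $n$. When the fiber
has its homotopy in an even dimension, the above model is $A\otimes S$ with
the perturbed differential
\begin{equation}
 d=d_A+\sum_i\omega_i\partial_i .
\end{equation}
This is the rational counterpart of the cohomology model of [1].

\begin{lemma}
Let $f_n$ be either the maps $S_n^{\,a}\to S_{n+1}^{\,b}$ given by a fixed
matrix of linear forms in the $u_i$, or the maps
$S_{n+1}^{\,a}\to S_n^{\,b}$ given by a fixed matrix of linear forms in the
$\partial_i$. Then $\sum_n(\operatorname{rank}f_n)\,t^n$ is a rational
function. A nonzero linear form in the $\partial_i$ maps $S_{n+1}$ onto
$S_n$.
\end{lemma}

\begin{proof}
In the first case the image is a finitely generated graded $S$-module, and
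Hilbert's theorem applies. Under the pairing
$\langle f,g\rangle=f(\partial)g$ on $S_n$, the operator $\partial_i$ is
adjoint to multiplication by $u_i$. This reduces the second case to the
first. It also gives the last assertion, since multiplication by a nonzero
form is injective.
\end{proof}

We shall see that the lemma fails completely when the two kinds of matrices
are used together. To state how, we need a notion of computability. A
function of $n\ge1$ and of finitely many integers from $[0,n]$ is
\emph{computable in logarithmic space} if some Turing machine, given the
arguments in binary notation, computes it using at most $c\log_2(n+1)$ cells,
where $c$ is a constant. A set is \emph{decidable in logarithmic space} if its
characteristic function is computable in this sense. For
$x\in[0,n]^l\cap\Z^l$ let $\langle x\rangle$ be the number whose digits in
base $n+1$ are the coordinates of $x$. Below we write simply $[0,n]^l$ for
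this set of integer points.

\begin{definition}
A \emph{uniform family} is a sequence of square integer matrices
$$ M_n=\big(M_n(x,y)\big)_{x,y\in[0,n]^l},\qquad n\ge1, $$
with $l$ fixed, such that $|M_n(x,y)|\le(n+1)^l$ and the function
$M_n(x,y)$ of $(n,x,y)$ is computable in logarithmic space. The numbers
$\dim\ker M_n$ form its \emph{nullity sequence}.
\end{definition}

Every sequence $\phi(n)\in\N$ which is bounded by a polynomial and computable
in logarithmic space is a nullity sequence. Indeed, choose $l$ with
$\phi(n)\le(n+1)^l$, and take the diagonal matrix whose entry at $x$ is $0$ if
$\langle x\rangle<\phi(n)$ and $1$ otherwise.

A \emph{register program} is a finite program working with $w$ registers,
each of which holds an integer from $[0,n]$. It can add or subtract $1$, and
it can test whether a register holds $0$ or $n$. The next fact is classical
(see [15]).

\begin{lemma}
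Let a set $Z$ of pairs $(n,x)$, $x\in[0,n]^l$, be decidable in logarithmic
space. For every sufficiently large $w$ there is a register program which,
started with $x_1,\dots,x_l,0,\dots,0$ in its registers, decides whether
$(n,x)\in Z$ and halts with the registers as it found them.
\end{lemma}

\begin{proof}
A register stores $\lfloor\log_2(n+1)\rfloor\ge\frac12\log_2(n+1)$ binary
digits. With the help of spare registers one can copy, compare, double and
halve by loops, and hence read or change a digit in a given position. So a
bounded number of registers can hold the tape and the head position of the
Turing machine. The program imitates this machine on a copy of $(n,x)$ and
then clears the additional registers.
\end{proof}

The program is obtained effectively from the machine and the constant $c$.
All the constructions below are effective as well.

\section{Auxiliary Systems of Equations}

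Let $k\ge2$, let $\xi_1,\dots,\xi_k$ be indeterminates, and let $E$ be a
vector space with a finite basis. A \emph{relation} is a nonzero expression
$$ \rho=\sum_e\rho_e\,e,\qquad \rho_e=\sum_i\rho_{ei}\,\xi_i,\qquad
   \rho_{ei}\in\Q, $$
where $e$ runs through the basis. The linear forms $\rho_e$ are its
\emph{entries}. Substituting $u_i$ or $\partial_i$ for $\xi_i$ we obtain maps
$\rho(u)$ and $\rho(\partial)$ from $S$ to $E\otimes S$.

\begin{definition}
A \emph{system} $\Sigma$ consists of $k$, $E$ and two finite lists $I$, $J$
of relations. For $n\ge0$ we put
$$ C_n(\Sigma)=(E\otimes S_n)\Big/\Big(\sum_{\rho\in I}\rho(u)S_{n-1}
   +\sum_{\rho\in J}\rho(\partial)S_{n+1}\Big). $$
Two systems are \emph{similar} if they have the same $k$, $E$, $J$ and the
same length $|I|$. A system is \emph{normal} if

(N1) the entries of each $\rho\in I$ span the space of all linear forms;

(N2) the matrix $(\rho_e(u))$, $\rho\in I$, has rank $\dim E$ over the field
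of fractions of $S$;

(N3) $I$ and $J$ are nonempty, and $s=\dim E+7|I|+2|J|$ is even and at least
$12$.
\end{definition}

\begin{lemma}
Every system can be replaced by a normal one with the same numbers
$\dim C_n$, in such a way that similar systems remain similar.
\end{lemma}

\begin{proof}
Adjoin a variable $u_0$ and basis vectors $e'_0,\dots,e'_k$. Add to $J$ the
relations $\xi_1e'_i$, and add to $I$ the relations $\xi_0e$ for all basis
vectors $e$, old and new. The former kill $e'_i\otimes S$ by Lemma 2.1, and
the latter kill the multiples of $u_0$. The old relations preserve the degree
in $u_0$. Hence $C_n$ is unchanged.

Now put $\sigma=\sum_{i=0}^k\xi_ie'_i$. Replace each $\rho\in I$ by
$\rho+\sigma$, and then add $\sigma$ to $I$ once or twice, so that $s$ becomes
even. This does not change $C_n$, because the relations of $J$ kill every
$e'_i\otimes S$. The entries at $e'_0,\dots,e'_k$ give (N1). The differences
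$(\xi_0e+\sigma)-\sigma$ give (N2), and (N3) is clear.
\end{proof}

Let $\Omega_n$ be the set of $a\in\N^k$ with $a_1+\dots+a_k=n$, and let
$\eps_i$ be the $i$th unit vector. A linear functional on $E\otimes S_n$ is a
collection of functions $F_e:\Omega_n\to\Q$, where $F_e(a)$ is its value on
$e\otimes u^a$. We call these functions the \emph{unknowns}. The space dual
to $C_n(\Sigma)$ consists of the solutions of the equations
\begin{align}
 \sum_{e,i}\rho_{ei}\,F_e(b+\eps_i)&=0,
     \qquad \rho\in I,\quad b\in\Omega_{n-1},\\
 \sum_{e,i}\rho_{ei}\,c_i\,F_e(c-\eps_i)&=0,
     \qquad \rho\in J,\quad c\in\Omega_{n+1},
\end{align}
the terms with $c_i=0$ being omitted. Note that any linear equation
$\sum\lambda_eF_e=0$ with constant coefficients can be imposed, by putting
$\xi_1\sum\lambda_ee$ in $J$.

By an \emph{operator} we mean a sequence of linear maps
$K_n:\Q^{\Omega_n}\to\Q^{\Omega_n}$, $n\ge0$.

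\begin{definition}
An operator $K$ is \emph{definable} if there is a system with two
distinguished unknowns $F$, $G$ and with the following property. For every
$n$ and every choice of the function $F$ on $\Omega_n$ the system has exactly
one solution, and in this solution $G=K_nF$.
\end{definition}

Let $\chi_a$ be the characteristic function of the point $a$. For $i\ne j$
define the operator $T_{ij}$ by
$$ T_{ij}\chi_a=\chi_{a-\eps_i+\eps_j}\ \text{ if } a_i>0,\qquad
   T_{ij}\chi_a=0\ \text{ if } a_i=0 . $$

\begin{lemma}
The definable operators form a $\Q$-algebra with unit which contains all
$T_{ij}$. If a square matrix of definable operators is invertible for every
$n$, then the entries of its inverse are definable.
\end{lemma}

\begin{proof}
The equation $G=F$ defines the identity. To obtain linear combinations and
compositions, take disjoint copies of the given systems and join their
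distinguished unknowns by linear equations.

For $T_{ij}$ take three unknowns $F,G,H$ and the equations
$$ G(b+\eps_j)=F(b+\eps_i),\qquad c_i\,G(c-\eps_i)=c_j\,H(c-\eps_j), $$
which have the forms (3.1) and (3.2). The first determines $G(a)$ when
$a_j>0$. The instances of the second with $c_j=0$ say exactly that $G(a)=0$
when $a_j=0$. Thus $G=T_{ij}F$. The instances with $c_j>0$ determine each
value of $H$ once and impose no further condition.

Let $(K^{pq})$ be an invertible matrix and fix $p_0$. Take unknowns $F$ and
$G_q$, and for each pair $(p,q)$ take a system defining $K^{pq}G_q$. Require
that $\sum_qK^{pq}G_q$ be $F$ for $p=p_0$ and $0$ for the other $p$. For each
$F$ there is exactly one solution, and in it $G_q=(K^{-1})^{qp_0}F$.
\end{proof}

\section{Transformation of a Uniform Family into a System}

We regard a point of $\N^k$ as a distribution of pebbles among $k$ boxes, so
that $T_{ij}$ moves one pebble from box $i$ to box $j$. Let $k=2w+4$. The
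boxes $2i-1$ and $2i$, $1\le i\le w$, will form the $i$th register, and the
last four boxes are spare. For $n\ge1$, $l\le w$ and $x\in[0,n]^l$ put
$$ [n;x]=(x_1,n-x_1,\ \dots,\ x_l,n-x_l,\ 0,n,\ \dots,\ 0,n,\ 0,0,0,0)
   \in\Omega_{wn}. $$
For a set $Z$ of pairs $(n,x)$ let $\Pi_Z$ be the operator which fixes
$\chi_{[n;x]}$ for $(n,x)\in Z$ and kills every other $\chi_a$.

\begin{lemma}
If $Z$ is decidable in logarithmic space, then $\Pi_Z$ is definable for every
sufficiently large $w$.
\end{lemma}

\begin{proof}
Consider programs with finitely many states, among them an initial, an
accepting and a rejecting state. The last two have no instruction. Every
other state $q$ has one instruction of the following form: if box $i$ is
nonempty, move a pebble from it to box $j$ and go to the state $q'$;
otherwise go to the state $q''$. Such a program can test a box for emptiness
without changing it, by moving a pebble out and back.

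There is a program which, started at any $a\in\N^k$, halts at the same point
$a$, and accepts exactly when $a=[n;x]$ with $(n,x)\in Z$. It first checks
that the spare boxes are empty. Next it checks that any two registers contain
the same total number of pebbles. To do so it empties them in step, using one
spare box for each of their four boxes, and afterwards returns the pebbles.
It then checks that this common total $n$ is positive and that the boxes
$2i-1$, $l<i\le w$, are empty. If a check fails it rejects. Otherwise it runs
the program of Lemma 2.2.

Let $\Theta$ be the following matrix of definable operators, indexed by the
states. The instruction at $q$ contributes $T_{ij}$ to the entry $(q',q)$ and
$1-T_{ji}T_{ij}$ to the entry $(q'',q)$. The columns of the two halting
states are zero. Since $1-T_{ji}T_{ij}$ is the projector onto the points with
$a_i=0$, the matrix $\Theta$ sends the basis vector of a configuration
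$(q,a)$ to that of the next configuration, or to $0$ if $q$ is a halting
state. So its $\ell^1$ operator norm is at most $1$ for every $n$, and
$$ (1-\tfrac12\Theta)^{-1}=\sum_{m\ge0}2^{-m}\Theta^m . $$

Let $K_+$ and $K_-$ be the entries of this inverse in the column of the
initial state and in the rows of the accepting and the rejecting state. They
are definable by Lemma 3.2. If the program accepts $a$ after $m$ steps, then
$K_+\chi_a=2^{-m}\chi_a$ and $K_-\chi_a=0$. If it rejects, the roles are
exchanged. Hence $K_++K_-$ is invertible and $\Pi_Z=K_+(K_++K_-)^{-1}$.
\end{proof}

\begin{proposition}
For every uniform family $M_n$ there are an integer $w\ge1$ and similar
normal systems $\Sigma$, $\Sigma'$ such that
$$ \sum_{m\ge0}\dim C_m(\Sigma)\,t^m=\sum_{n\ge1}(\dim\ker M_n)\,t^{wn},
   \qquad C_m(\Sigma')=0\ \text{ for all } m . $$
\end{proposition}

\begin{proof}
Let the first $3l$ registers hold three vectors $x,y,c\in[0,n]^l$. Denote by
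$\Pi_0$, $\Pi_1$, $\Pi_+$, $\Pi_-$ the projectors corresponding to the
conditions
$$ x=c=0,\qquad y=c=0,\qquad \langle c\rangle<M_n(x,y),\qquad
   \langle c\rangle<-M_n(x,y). $$
By Lemma 4.1 we can choose $w$ so that all four are definable.

The operators $T_{ij}$ are nilpotent on each $\Q^{\Omega_m}$, and therefore
$$ U_i=(1-T_{2i,\,2i-1})^{-1},\qquad D_i=(1-T_{2i-1,\,2i})^{-1} $$
are definable. Applied to a point whose $i$th register holds $v$, the
operator $U_i$ gives the sum over all values $\ge v$ of this register, and
$D_i$ gives the sum over all values $\le v$. Let $U$ be the product of the
$U_i$ over the registers of $x$ and $c$. Let $D$ be the product of the $D_i$
over the registers of $y$ and $c$. Put $K=\Pi_1D(\Pi_+-\Pi_-)U$. Since
$|M_n(x,y)|\le(n+1)^l$, counting the admissible $c$ gives
\begin{equation}
 K\chi_{[n;0,y,0]}=\sum_xM_n(x,y)\,\chi_{[n;x,0,0]} .
\end{equation}

Take an unknown $F$ and systems defining $\Pi_0F$ and $G=KF$, and impose the
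equation $F=\Pi_0F$. The solutions on $\Omega_m$ correspond to the functions
of $y\in[0,n]^l$ if $m=wn$ with $n\ge1$. For the other $m$ there is only the
zero solution. Now add the $k$ equations $G(b+\eps_i)=0$ of the form (3.1).
For $m\ge1$ they say that $G=0$, so by (4.1) the solutions on $\Omega_{wn}$
form the space $\ker M_n$. If we add instead the $k$ equations
$F(b+\eps_i)=0$, we obtain a similar system with no nonzero solution. It
remains to apply Lemma 3.1 to both systems.
\end{proof}

\section{Algebraic Model}

We now write the relations of a system into the obstruction classes of two
fibrations. These classes will be exterior forms of nearly maximal degree.
Their products then vanish, and they act nontrivially only on a few low
exterior powers.

Let $\Sigma$ be a normal system. To each member $\rho$ of $I$ assign a space
$G_\rho$ with a basis of $7$ vectors, and to each member of $J$ a space
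$G_\rho$ with a basis of $2$ vectors. We call these vectors
\emph{$I$-auxiliary} and \emph{$J$-auxiliary}. Let $\gamma_\rho$ be the
exterior product of the basis of $G_\rho$. The space
$$ W=E\oplus\bigoplus_\rho G_\rho $$
has dimension $s$. Let $V$ be its dual. For a set $T$ of basis vectors of $W$
let $v_T\in\Lambda V$ be the product of the dual vectors. Contraction makes
$\Lambda W$ a free $\Lambda V$-module on a generator of $\Lambda^sW$. So we
may identify
\begin{equation}
 \Lambda^{s-i}V=\Lambda^iW,
\end{equation}
and multiplication by $v_T$ on the left side becomes contraction with $v_T$
on the right side. Put
\begin{align*}
 \omega_i&=\sum_{\rho\in J}\sum_e\rho_{ei}\;e\wedge\gamma_\rho\
      \in\ \Lambda^3W=\Lambda^{s-3}V,\\
 \eta_i&=\sum_{\rho\in I}\sum_e\rho_{ei}\;e\wedge\gamma_\rho\
      \in\ \Lambda^8W=\Lambda^{s-8}V,
\end{align*}
and let $\delta=\sum\omega_i\partial_i$ and $\eta=\sum\eta_iu_i$.

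\begin{definition}
Fix an odd integer $\mu\ge3$. The \emph{model} of $\Sigma$ is the algebra
$\Lambda V\otimes S\otimes\Lambda(z)$ with
\begin{gather*}
 |V|=\mu,\qquad |u_i|=\nu=(s-3)\mu-1,\qquad |z|=\kappa=(s-8)\mu+\nu-1,\\
 dV=0,\qquad du_i=\omega_i,\qquad dz=\eta .
\end{gather*}
\end{definition}

Since $s$ is even, $\nu$ is even and $\kappa$ is odd. We have $d^2=0$,
because $\eta_i\omega_i$ lies in $\Lambda^{2s-11}V$, which is zero for
$s\ge12$. By Section 2 there are fibrations
\begin{equation}
 K(\Z^k,\nu)\to Y_\Sigma\to K(\Z^s,\mu),\qquad
 K(\Z,\kappa)\to X_\Sigma\to Y_\Sigma
\end{equation}
such that $(\Lambda V\otimes S,\delta)$ is a model of $Y_\Sigma$ and the whole
algebra is a model of $X_\Sigma$. As $\mu<\nu<\kappa$, the nonzero homotopy
groups of $X_\Sigma$ are $\Z^s$, $\Z^k$ and $\Z$.

\begin{theorem}
For a sequence $\phi(1),\phi(2),\dots$ the following conditions are
equivalent.

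{\rm (i)} There are a finite Postnikov system $X$ and integers $N\ge1$,
$r\ge0$ such that $b_{Nn+r}(X)=\phi(n)$ for all $n\ge1$.

{\rm (ii)} $\phi$ is the nullity sequence of a uniform family.

{\rm (iii)} There are $X$, $N$, $r$ as in {\rm (i)} such that $X$ has exactly
three nonzero homotopy groups, all of them free, and
$$ P_X(t)=R(t)+(t^{r-1}+t^r)\sum_{n\ge1}\phi(n)\,t^{Nn} $$
with a rational function $R$.

The space in {\rm (iii)} can be chosen as highly connected as one wishes.
\end{theorem}

The proof rests on a computation of the cohomology of the model. Write
$A^j=\Lambda^jV\otimes S$ and $A^j_n=\Lambda^jV\otimes S_n$. For
$f,g\in\Lambda V\otimes S$ we have
$$ d(f+zg)=\delta f+\eta g-z\,\delta g . $$
The map $\delta$ vanishes on $A^j$ for $j>3$, and multiplication by $\eta$
vanishes on $A^j$ for $j>8$. Hence the model is the direct sum of a complex
with zero differential and of the two-term complexes
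\begin{align}
 A^{3-i}\oplus zA^{8-i}&\longrightarrow A^{s-i}, && 0\le i\le3,\\
 zA^4&\longrightarrow A^{s-4},&&\\
 zA^j&\longrightarrow A^{s-8+j}\oplus zA^{s-3+j}, && 0\le j\le3 .
\end{align}
No summand occurs twice in this list, since $s\ge12$.

\begin{lemma}
For $i=1$ the cokernel of {\rm (5.3)} in $A^{s-1}_n$ is $C_n(\Sigma)$ if
$n\ge1$. For $n=0$ it has dimension $\dim C_0(\Sigma)+7|I|$.
\end{lemma}

\begin{proof}
By (5.1) the target is $W\otimes S_n$. Let $|T|=7$. The contraction of $\eta$
with $v_T$ vanishes except in two cases. If $T$ is the basis of some
$G_\rho$, $\rho\in I$, it is $\pm\rho(u)$. If $T$ is obtained from this basis
by replacing one vector $b$ by a basis vector $e$ of $E$, it is
$\pm\rho_e(u)\,b$. In the same way, for $|T|=2$ the contractions of $\delta$
are $\pm\rho(\partial)$ and $\pm\rho_e(\partial)\,b$, where $\rho\in J$ and
$b$ is a basis vector of $G_\rho$. Thus the cokernel is the direct sum of
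$C_n(\Sigma)$ and of the spaces
$$ G_\rho\otimes\Big(S_n\Big/\sum_e\rho_e(u)S_{n-1}\Big),\ \ \rho\in I,
 \qquad
 G_\rho\otimes\Big(S_n\Big/\sum_e\rho_e(\partial)S_{n+1}\Big),\ \ \rho\in J.$$
By (N1) the former vanish for $n\ge1$, and for $n=0$ each has dimension $7$.
The latter vanish by Lemma 2.1.
\end{proof}

\begin{lemma}
The image of each of the other maps {\rm (5.3)--(5.5)} has a rational Hilbert
series, which is the same for similar normal systems.
\end{lemma}

\begin{proof}
Write $A^j=P^j\oplus Q^j$. Here $Q^j$ is generated over $S$ by the $v_T$ for
which $T$ contains a $J$-auxiliary vector, and $P^j$ is generated by the other
$v_T$. The form of $\eta$ and $\delta$ shows that
\begin{equation}
 \eta Q^j=0\ \text{ for all } j,\qquad \delta P^j=0\ \text{ for } j\ge2 .
\end{equation}

We first describe $\eta A^j$ for $j\le6$. On $P^0=S$ multiplication by $\eta$
is injective. On $P^1$ it is given, up to signs, by
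$$ v_e\mapsto\sum_{\rho\in I}\rho_e(u)\,\gamma_\rho,\qquad
   v_b\mapsto\rho(u)\wedge(\gamma_\rho/b). $$
Here $b$ is a basis vector of $G_\rho$, $\rho\in I$, and $\gamma_\rho/b$ is
the product of the other six. These elements are linearly independent over
$S$ by (N2), so $\eta$ is injective on $P^1$ too.

Let $2\le j\le6$ and $|T|=j$. If $\eta v_T\ne0$, then $T$ contains an
$I$-auxiliary vector, which determines $\rho$. Hence $\eta A^j$ is the sum of
the modules
$$ (\rho(u)\wedge g)\,S\qquad\text{and}\qquad g'\otimes\sum_e\rho_e(u)S, $$
where $\rho\in I$, and $g$ and $g'$ are products of $7-j$ and $8-j$ basis
vectors of $G_\rho$. The sum is direct because $7-j\ge1$. The first module is
free of rank one. By (N1) the second is a copy of the ideal
$(u_1,\dots,u_k)$. So for every $j\le6$ the Hilbert series of $\eta A^j$ is
rational and is the same for similar systems. By Lemma 2.1 this also holds
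for $\delta A^j$ and $\delta Q^j$, since similar systems have the same
$\delta$.

The map (5.4) has the image $\eta A^4$. The kernel of (5.5) is
$$ z\big(\ker(\eta|P^j)\oplus\ker(\delta|Q^j)\big). $$
This follows from (5.6) for $j\ge2$. For $j\le1$ it follows from $\eta Q^j=0$
and the injectivity of $\eta$ on $P^j$. Hence the rank of (5.5) is the sum of
the ranks of $\eta|A^j$ and $\delta|Q^j$.

Consider (5.3). For $i=0$ it is onto by Lemma 2.1, since every entry
$\rho_e(\partial)$, $\rho\in J$, is a contraction of $\delta$. For $i=2,3$
each exterior monomial occurring in $\eta A^{8-i}\subset\Lambda^iW\otimes S$
contains an $I$-auxiliary vector, while no monomial occurring in
$\delta A^{3-i}$ does. So the image is the direct sum of these two spaces.
\end{proof}

\begin{proposition}
Let $\Sigma$ be a normal system and $r=(s-1)\mu$. Then
$b_{\nu n+r}(X_\Sigma)=\dim C_n(\Sigma)$ for all $n\ge1$, and
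$$ P_{X_\Sigma}(t)=R(t)+(t^{r-1}+t^r)\sum_{n\ge0}\dim C_n(\Sigma)\,t^{\nu n},
$$
where $R$ is a rational function which is the same for similar systems.
\end{proposition}

\begin{proof}
Modulo $\nu$ we have $1\equiv(s-3)\mu$. So $\mu$ is invertible modulo $\nu$,
and $\kappa\equiv-5\mu$. The degrees occurring in $A^j$ and in $zA^j$ are
therefore congruent to $j\mu$ and to $(j-5)\mu$. For $0\le j\le s$ the numbers
$j$ and $j-5$ differ from $s-1$ by at most $s+4$, while
$\nu\ge3s-10>s+4$. Thus the part of the model of degree $\nu n+r$ is exactly
$A^{s-1}_n$. It consists of cocycles, and Lemma 5.1 gives the first
assertion.

The Poincar\'e series is the Hilbert series of the model minus $1+t^{-1}$
times the Hilbert series of the image of $d$. By Lemma 5.1 the part of this
image lying in $A^{s-1}$ has the Hilbert series
$$ t^r\Big(\frac{s}{(1-t^\nu)^k}-7|I|
   -\sum_{n\ge0}\dim C_n(\Sigma)\,t^{\nu n}\Big). $$
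The rest of the image is covered by Lemma 5.2.
\end{proof}

\begin{proof}[Proof of Theorem $5.1$]
Assume (ii) and take the system $\Sigma$ of Proposition 4.1. By Proposition
5.1 the space $X_\Sigma$ satisfies (iii) with $N=w\nu$. It is
$(\mu-1)$-connected, and $\mu\ge3$ is an arbitrary odd number. Clearly (iii)
implies (i).

Assume (i). Take a model of $X$ which is free on finitely many generators,
with the basis of monomials. After multiplying $d$ by a positive integer we
may suppose that its matrix is integral. The cohomology in degree $Nn+r$ is
isomorphic to the kernel of the matrix
$$ L_n=d^{\,t}d+d\,d^{\,t} $$
acting on the monomials of this degree, where $d^{\,t}$ is the transpose.

The differential changes the vector of exponents of a monomial by one of
finitely many fixed vectors. The corresponding coefficient is a linear
function of the exponents of the even generators, depending on which odd
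generators are present. So an entry of $L_n$ is found from the two vectors of
exponents by a bounded number of arithmetic operations, and it is $O(n^2)$.

The exponents are at most $Nn+r$. Writing them in base $n+1$, we identify the
monomials of degree $Nn+r$ with a subset of $[0,n]^l$, for a fixed $l$, which
is decidable in logarithmic space. Extend $L_n$ by the identity matrix on the
complement. If $l$ is large enough, we obtain a uniform family with the
nullity sequence $\phi$. This proves (ii).
\end{proof}

\section{Multiplicative Structure for One Fibration}

The last fiber in (5.2) is rationally a sphere, so the Betti numbers of
$X_\Sigma$ are determined by the multiplication by one class in
$H^*(Y_\Sigma)$. The next theorem shows that all the complexity lies in this
multiplication, and that the number three in Theorem 5.1 cannot be lowered.

\begin{theorem}
{\rm (i)} Let $Y\to B$ be a fibration with the fiber $K(\pi,n)$, where
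$n\ge2$, $\pi$ is finitely generated, and $B$ is simply connected of finite
type. If $H^*(B)$ is finite dimensional, or if $B$ is an Eilenberg--MacLane
space, then $P_Y(t)$ is rational. In particular, a finite Postnikov system
with at most two nonzero homotopy groups has a rational Poincar\'e series.

{\rm (ii)} For every nullity sequence $\phi$ there are a finite Postnikov
system $Y$ with two nonzero homotopy groups, a homogeneous class
$h\in H^*(Y)$ and integers $N$, $r$ such that the algebra
$H^*(Y)/hH^*(Y)$ has dimension $\phi(n)$ in degree $Nn+r$ for all $n\ge1$.
\end{theorem}

\begin{proof}
(i) If $H^*(B)$ is finite dimensional, then $B$ has a finite dimensional
model $A$, namely a truncation of its minimal model. For odd $n$ the model of
$Y$ is then finite dimensional. For even $n$ the operators $\partial_i$
commute with the differential (2.1), and the graded dual of $A\otimes S$ is a
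finitely generated module over $\Q[\partial_1,\dots,\partial_k]$. So is its
homology, and Hilbert's theorem applies.

This covers $B=K(\pi',m)$ with $m$ odd. If $m$ is even, $B$ has as a model a
polynomial ring $A$ with zero differential. For even $n$ all $\omega_i$ then
vanish. For odd $n$ the model of $Y$ is a finitely generated differential
$A$-module. In both cases the series is rational.

(ii) Take $\Sigma$ from Proposition 4.1, and put $Y=Y_\Sigma$, $h=[\eta]$,
$N=w\nu$ and $r=(s-1)\mu$. As in the proof of Proposition 5.1, the parts of
$\Lambda V\otimes S$ of degrees $Nn+r$ and $Nn+r-|h|$ are $A^{s-1}_{wn}$ and
$A^7_{wn-1}$. Both consist of cocycles. So the quotient in question is the
cokernel computed in Lemma 5.1.
\end{proof}

\section{Irrationality and Undecidability of the Poincar\'e Series}

Recall that a bounded sequence of integers whose generating function is
rational satisfies a linear recurrence, and hence is eventually periodic.

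\begin{corollary}
There is a finite Postnikov system $X$ with three nonzero homotopy groups
such that, for some $N$, $r$ and all $n\ge1$,
$$ b_{Nn+r}(X)=\begin{cases}1&\text{if $n$ is prime,}\\
   0&\text{otherwise.}\end{cases} $$
Its Poincar\'e series is not rational, and has the unit circle as a natural
boundary.
\end{corollary}

\begin{proof}
Trial division tests the primality of $n$ in logarithmic space, so Theorem
5.1(iii) gives $X$. The sequence is not eventually periodic, and therefore
$P_X$ is not rational. The coefficients of $P_X$ are integers of polynomial
growth, so its radius of convergence is $1$. By the theorem of P\'olya and
Carlson [16], a power series with integer coefficients and radius of
convergence $1$ is either rational or has the unit circle as a natural
boundary.
\end{proof}

\begin{corollary}
For every finite Postnikov system $X$ there is one, $X'$, with only three
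nonzero homotopy groups such that
$$ P_{X'}(t)-(t^{r-1}+t^r)\,P_X(t^N) $$
is a rational function for some $N\ge1$ and $r\ge1$.
\end{corollary}

\begin{proof}
Apply Theorem 5.1 to $\phi(n)=b_n(X)$.
\end{proof}

In the last theorem a space is presented by its minimal model, that is, by
the degrees of the generators and the rational coefficients of their
differentials.

\begin{theorem}
For finite Postnikov systems with three nonzero homotopy groups there is no
algorithm which decides

{\rm (i)} whether the Poincar\'e series of a given space is rational;

{\rm (ii)} whether two given spaces have the same Betti numbers in all
dimensions.

Assertion {\rm (ii)} holds even for two fibrations with the same fiber
$K(\Z,\kappa)$ over the same base.
\end{theorem}

\begin{proof}
Given a Turing machine, put $\phi(n)=1$ if $n=2^j$ and the machine halts on
the empty tape within $j$ steps, and put $\phi(n)=0$ otherwise. This sequence
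is computable in logarithmic space, with a constant which can be read off from
the machine. From it we construct effectively the systems $\Sigma$, $\Sigma'$
of Proposition 4.1 and the models of $X_\Sigma$ and $X_{\Sigma'}$ with
$\mu=3$. These models are minimal, since their differentials are decomposable.
The systems are similar, so we may take $Y_\Sigma=Y_{\Sigma'}$. By Proposition
5.1,
$$ P_{X_{\Sigma'}}(t)=R(t),\qquad
   P_{X_\Sigma}(t)=R(t)+(t^{r-1}+t^r)\sum_{n\ge1}\phi(n)\,t^{w\nu n}. $$
If the machine never halts, the two series are equal and rational. If it
halts, the support of $\phi$ consists of all sufficiently large powers of
$2$. Then $\phi$ is not eventually periodic, so $P_{X_\Sigma}$ is irrational
and differs from $P_{X_{\Sigma'}}$. An algorithm for (i) or (ii) would
therefore solve the halting problem.
\end{proof}

\bigskip
\centerline{\sc References}
\medskip

1. N. Berikashvili, An algebraic model of fibration with the fiber
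$K(\pi,n)$-space. {\em Georgian Math. J.} {\bf 3}(1996), 27--48.

2. T. Kadeishvili and S. Saneblidze, A cubical model for a fibration.
{\em J. Pure Appl. Algebra} {\bf 196}(2005), 203--228.

3. E. H. Brown, Finite computability of Postnikov complexes.
{\em Ann. Math.} {\bf 65}(1957), 1--20.

4. M. \v Cadek, M. Kr\v c\'al, J. Matou\v sek, L. Vok\v r\'\i nek and
U. Wagner, Polynomial-time computation of homotopy groups and Postnikov
systems in fixed dimension. {\em SIAM J. Comput.} {\bf 43}(2014), 1728--1780.

5. D. J. Anick, A counterexample to a conjecture of Serre.
{\em Ann. Math.} {\bf 115}(1982), 1--33.

6. D. J. Anick, Diophantine equations, Hilbert series, and undecidable
spaces. {\em Ann. Math.} {\bf 122}(1985), 87--112.

7. S. D. Cutkosky and V. Srinivas, On a problem of Zariski on dimensions of
linear systems. {\em Ann. Math.} {\bf 137}(1993), 531--559.

8. M. \v Cadek, M. Kr\v c\'al, J. Matou\v sek, L. Vok\v r\'\i nek and
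U. Wagner, Extendability of continuous maps is undecidable.
{\em Discrete Comput. Geom.} {\bf 51}(2014), 24--66.

9. F. Manin, Rational homotopy type and computability. arXiv:2007.10632.

10. J. Denef and L. Lipshitz, Power series solutions of algebraic
differential equations. {\em Math. Ann.} {\bf 267}(1984), 213--238.

11. E. W. Mayr and A. R. Meyer, The complexity of the word problems for
commutative semigroups and polynomial ideals.
{\em Adv. Math.} {\bf 46}(1982), 305--329.

12. E. Allender, R. Beals and M. Ogihara, The complexity of matrix rank and
feasible systems of linear equations.
{\em Comput. Complexity} {\bf 8}(1999), 99--126.

13. D. Sullivan, Infinitesimal computations in topology.
{\em Publ. Math. IH\'ES} {\bf 47}(1977), 269--331.

14. Y. F\'elix, S. Halperin and J.-C. Thomas, Rational homotopy theory.
{\em Springer, New York,} 2001.

15. P. C. Fischer, A. R. Meyer and A. L. Rosenberg, Counter machines and
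counter languages. {\em Math. Systems Theory} {\bf 2}(1968), 265--283.

16. F. Carlson, \"Uber Potenzreihen mit ganzzahligen Koeffizienten.
{\em Math. Z.} {\bf 9}(1921), 1--13.

\end{document}
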